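\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\inv}{inv}
\newcommand{\BH}{\mathbb H}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CM}{\mathcal M}
\newcommand{\CT}{\mathcal T}

\begin{document}

\title[Counting filling multicurves]{Counting filling multicurves by self-intersection number: an exact formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an exact formula for the number of mapping class group orbits of filling multicurves with $k$ self-intersections, counted with automorphisms, on every orientable surface of finite type with Euler characteristic at most $-2$. Up to a constant and a power of the Euler product, the generating function is a quasimodular form. The proof runs Mirzakhani's integration over moduli space with curves in place of hyperbolic metrics. It also gives an enumerative meaning to the $q$-deformed Weil--Petersson volumes.
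\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be a compact oriented surface of genus $g$ with $n\geq0$ boundary components and Euler characteristic $\chi<0$. Bonahon \cite{Bon} placed closed curves and hyperbolic metrics in a single space, that of geodesic currents. A metric with cusps has no Liouville current on $\Sigma$, and Trin \cite{Trin} showed that long closed curves with controlled self-intersection number can replace it in Bonahon's proof of Thurston's compactification. Here we take this substitution literally. We regard filling multicurves as the points of a discrete Teichm\"uller space, graded by self-intersection number, and we compute the volume of its quotient by the mapping class group.

A \emph{multicurve} is a finite multiset $\gamma$ of free homotopy classes of unoriented, primitive, non-peripheral closed curves, not necessarily simple. Its minimal number of double points is $\cro(\gamma)=\frac12i(\gamma,\gamma)$. It is \emph{filling} if it crosses every essential simple closed curve. Let $\Mod(\Sigma)$ be the orientation-preserving mapping class group, with boundary components treated as labelled punctures, and set
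\[
F_{g,n}(k)=\sum_{[\gamma]}\frac1{|\Stab\gamma|},
\]
the sum being over the $\Mod(\Sigma)$-orbits of filling multicurves with $\cro(\gamma)=k$.

Counting curves by self-intersection number is a much studied problem. Sapir \cite{Sap} and Aougab--Souto \cite{AS} bounded the number of orbits of curves on a fixed surface; see also \cite{Par}. Cahn--Fanoni--Petri \cite{CFP} treated fixed $k$ and large genus, and Mondal \cite{Mon} treated the smallest possible value $k=2g-1$ on closed surfaces. Four-valent maps can be counted by classical methods. The difficulty is to select those which are in minimal position, and to identify those which represent the same homotopy class.

Our formula has two ingredients. The first is the family of Norbury's quasi-polynomials $N_{g,n}(b_1,\dots,b_n)$, which count integral metric ribbon graphs (Section~\ref{sec:norbury}). The second is the family of MacMahon's quasimodular forms
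\[
A_r=\sum_{0<m_1<\dots<m_r}\ \prod_{i=1}^r\frac{q^{m_i}}{(1-q^{m_i})^2}.
\]
The polynomials $e_k(j)=\prod_{i=0}^{k-1}(j^2-i^2)$ form a basis of $\BQ[j^2]$. Define a linear map $\Lambda$ on $\BQ[j^2]$ by
\[
\Lambda(e_0)=\Lambda(e_1)=0,\qquad \Lambda(e_k)=(-1)^k\frac{(2k)!}2A_{k-1}\quad(k\ge2).
\]
Applying $\Lambda$ in each of the variables $j_1,\dots,j_p$, set
\begin{equation}\label{eq:V}
V_{g,n}(b)=\sum_{p=0}^{3g-3+n}\frac1{p!}\,\Lambda^{\otimes p}N_{g,n+p}(b,2j_1,\dots,2j_p).
\end{equation}
We write $(q)_m=\prod_{i=1}^m(1-q^i)$, and $\chi(\CM_{g,n})$ for the orbifold Euler characteristic of moduli space.

\begin{theo}\label{main}
If $\chi=2-2g-n\le-2$, then
\[
\chi(\CM_{g,n})+\sum_{k\geq1}F_{g,n}(k)\,q^k=(q)_\infty^{3\chi}\;V_{g,n}(0,\dots,0).
\]
The series $V_{g,n}(0,\dots,0)$ is a quasimodular form for $\mathrm{SL}_2(\BZ)$ of mixed weight at most $6g-6+2n$.
\end{theo}

\begin{exam}
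For the closed surface of genus two,
\[
V_{2,0}=-\tfrac1{240}+\tfrac1{40}A_1+\tfrac1{12}A_2-\tfrac9{80}A_1^2+\tfrac{35}{12}A_3-\tfrac{29}4A_1A_2+\tfrac{21}5A_1^3,
\]
and therefore
\[
\sum_kF_{2,0}(k)q^k=\tfrac{15}4q^3+\tfrac{823}{16}q^4+\tfrac{1959}5q^5+\tfrac{4383}2q^6+\cdots.
\]
The first coefficient is $45/12$, as it must be, since there are $45$ rooted four-valent maps of genus two with one face. At $q=0$ the form $V_{2,0}$ takes the Harer--Zagier value $-1/240$. For $q=e^{-\lambda}$ and $\lambda\to0$, the product $\lambda^6V_{2,0}$ tends to $43\pi^6/4320$, which is half the Weil--Petersson volume of $\CM_2$.
\end{exam}

To explain the proof, recall how Mirzakhani \cite{Mir} computes volumes. A McShane identity writes the length of a boundary component as a sum over pairs of pants. Wolpert's formula then shows that cutting along a curve of length $\ell$ produces the measure $\ell\,d\ell$. Both facts have exact analogues for systems of curves and arcs, once these are given the right weight. Let $Z_{g,n}(b)$ be the weighted number of filling systems with $b_i$ endpoints on the $i$-th boundary component, defined in \eqref{eq:Z}.

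\begin{theo}\label{bordered}
If $\chi<0$ and $b\neq(0,\dots,0)$, then $Z_{g,n}(b)=(q)_\infty^{3\chi}\,V_{g,n}(b)$.
\end{theo}

This argument says nothing about closed curves alone, because the McShane identity is empty when $b=0$. To reach Theorem~\ref{main} we distribute the crossings of $\gamma$ among the pairs of pants and one-holed tori of $\Sigma$, in the spirit of the Luo--Tan identity \cite{LT}. We do not compute the resulting local terms. We only show that their averages are the same on all surfaces, and we then eliminate them by adding arbitrarily many boundary components. This last step needs $\chi\le-2$. The pair of pants is covered by Proposition~\ref{pants}, but we prove no formula for closed curves on the one-holed torus. Our formulas count multicurves, and do not single out the connected ones.

The polynomials $V_{g,n}(b)$ are not new. Up to normalization they are Okuyama's discrete Weil--Petersson volumes \cite{Oku}, defined through the matrix model of \cite{JKMS} for the double-scaled SYK model. Do--Norbury \cite{DN} and Giacchetto--Maity--Mazenc \cite{GMM} proved that they converge to Weil--Petersson volumes as $q\to1$, and the latter derived a Mirzakhani-type recursion for them analytically. Budd \cite{Budd} related the planar maps of this model to chord diagrams in the disc. We use none of these results, but they suggested the series $t_j$ below. For $q=0$ our recursion is Norbury's, and its geometric proof goes back to \cite{ABC}. The quasimodularity in Theorem~\ref{main} parallels that of Eskin--Okounkov \cite{EO} for torus covers.

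\section{Preliminaries}

\subsection{Systems of curves and arcs}
Fix a hyperbolic metric with geodesic boundary on $\Sigma$, so that $\Gamma=\pi_1(\Sigma)$ acts on $\BH^2\supset\tilde\Sigma$. Each lift $\tilde c$ of one of the boundary components $\partial_1,\dots,\partial_n$ cuts off an open interval $H(\tilde c)\subset\partial\BH^2$.

A \emph{system} $\gamma$ consists of a multicurve and a finite multiset of homotopy classes of essential arcs, whose endpoints may slide along $\partial\Sigma$. We represent curves by geodesics and arcs by orthogeodesics. The lifts of the components, counted with multiplicity, are the \emph{strands} of $\gamma$. A strand has two \emph{ends}, each of which is a point of the limit set or an interval $H(\tilde c)$. Two strands \emph{cross} if their four ends are distinct and alternate. Then $\cro(\gamma)$ is the number of $\Gamma$-orbits of unordered crossing pairs. If $\gamma(a)$ denotes the multiplicity of the arc $a$, the \emph{weight} of $\gamma$ is
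\[
\wt(\gamma)=q^{\cro(\gamma)}\prod_{\text{arcs }a}\frac1{(q)_{\gamma(a)}}.
\]

A nonempty system is \emph{filling} if it crosses every essential simple closed curve. Its complement then consists of discs and peripheral annuli. Filling systems have finite stabilizers, and they form finitely many orbits once the numbers of crossings and of arcs are fixed. We can therefore define
\begin{equation}\label{eq:Z}
Z_{g,n}(b)=\sum_{[\gamma]}\frac{\wt(\gamma)}{|\Stab\gamma|}\in\BQ[[q]],
\end{equation}
summing over the orbits of filling systems with $b_i$ ends on $\partial_i$. It vanishes unless $\sum b_i$ is even, and $Z_{g,n}(0)=\sum_kF_{g,n}(k)q^k$. For a disconnected surface, $Z$ denotes the product over the components.

A boundary component with $b>0$ ends may also be \emph{marked}. This means that we fix $b$ points on it, require each of them to be the endpoint of exactly one arc, and take homotopies and mapping classes relative to these points. Arcs must still join distinct lifts of the boundary. The lifts of the marked points, placed in order in the intervals $H(\tilde c)$, then serve as ends in the definition of crossing. Boundary components are unmarked unless we say otherwise.

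\subsection{Tables}
A \emph{table} is an array $x=(x_{ij})$ of nonnegative integers whose rows and columns are totally ordered. Put $\inv x=\sum_{i<i',\,j>j'}x_{ij}x_{i'j'}$. The row sums $r_i$ and column sums $c_j$ are its \emph{margins}. For fixed margins with finite total $m$,
\begin{equation}\label{eq:finite}
\sum_x\frac{q^{\inv x}}{\prod(q)_{x_{ij}}}=\frac{(q)_m}{\prod(q)_{r_i}\prod(q)_{c_j}}.
\end{equation}
We also need \emph{periodic} tables. Here $\BZ$ acts by translations on the rows and on the columns, $x$ is invariant under the diagonal action, and inversions, products and the total $m$ are taken modulo $\BZ$. Summing over periodic tables with fixed margins, up to translation of the columns alone, we have
\begin{equation}\label{eq:periodic}
\sum_x\frac{q^{\inv x}}{\prod(q)_{x_{ij}}}=\frac{m(1-q^m)}{\prod(q)_{r_i}\prod(q)_{c_j}}.
\end{equation}

Indeed, tables index the double cosets of two parabolic subgroups in the symmetric group, respectively in the extended affine symmetric group. With $[k]!=(q)_k/(1-q)^k$, the double coset of $x$ has length generating function $q^{\inv x}\prod[r_i]!\prod[c_j]!/\prod[x_{ij}]!$. The symmetric group has generating function $[m]!$. In the periodic case we sum over $m$ cosets of the affine symmetric group, and each has generating function $(1-q^m)/(1-q)^m$ by Bott's formula \cite{Bott}.

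For $0<q<1$, each of these identities defines a probability law on the tables with given margins, which we call the \emph{table law}. It can be described as follows. A \emph{Mallows word} is a random word, finite or periodic, with $r_i$ letters $i$, chosen with probability proportional to $q^{\inv}$. Cut it into consecutive blocks of lengths $c_j$. The inversions of the word are those of the table of contents of the blocks, together with those inside the blocks. Hence this table follows the table law, and given the table each block is again a Mallows word.

\subsection{Norbury's polynomials}\label{sec:norbury}
For positive $b_i$, the number $N_{g,n}(b)$ counts ribbon graphs with positive integer edge lengths and labelled faces of perimeters $b_i$, each weighted by $1/|\mathrm{Aut}|$. These graphs are dual to the filling systems without crossings, so $N_{g,n}(b)$ is the constant term of $Z_{g,n}(b)$. We use the following results of Norbury \cite{Nor1,Nor2}.

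On each parity class of $b$, $N_{g,n}$ is a polynomial of degree at most $3g-3+n$ in the $b_i^2$; this defines it when some $b_i$ vanish. Moreover $N_{g,n}(0)=\chi(\CM_{g,n})$, and
\begin{equation}\label{eq:dil0}
N_{g,n+1}(b,2)-N_{g,n+1}(b,0)=(2g-2+n)N_{g,n}(b).
\end{equation}
We set $N_{g,0}=\chi(\CM_g)$ for $g\ge2$. Then \eqref{eq:dil0} also holds for $n=0$, because $N_{g,1}(2)=0$ and $\chi(\CM_{g,1})=(2-2g)\chi(\CM_g)$.

Put $t_0=1$ and, for $j\ge1$,
\[
t_j=(-1)^j\bigl(q^{\binom j2}+q^{\binom{j+1}2}\bigr),\qquad \tau_j=t_j+\delta_{j,1}.
\]
Thus $\tau_j$ is divisible by $q$ and by $q^{j-1}$. Put also
\[
\Phi(z)=\prod_{k\ge1}\frac{(1-q^k)^2}{(1-zq^k)(1-z^{-1}q^k)},\qquad y=z+z^{-1}-2.
\]
Then $1/\Phi=\sum_r(-y)^rA_r$ with $A_0=1$, and the Jacobi triple product identity gives
\begin{equation}\label{eq:jacobi}
\sum_{j\ge0}t_j(z^j+z^{-j})=-y\,(q)_\infty^3/\Phi(z).
\end{equation}
In particular $\sum t_j=\sum\tau_j=0$. Define
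\begin{equation}\label{eq:W}
W_{g,n}(b)=\sum_{p\ge0}\frac1{p!}\sum_{j_1,\dots,j_p\ge1}\tau_{j_1}\cdots\tau_{j_p}\,N_{g,n+p}(b,2j_1,\dots,2j_p),
\end{equation}
omitting the terms with $2g-2+n+p\le0$.

\begin{lemm}\label{W}
We have $W_{0,1}=W_{0,2}=0$. If $\chi<0$, then $W_{g,n}=(q)_\infty^{3\chi}V_{g,n}$ and
\begin{equation}\label{eq:dil}
\sum_{j\ge0}t_j\,W_{g,n+1}(b,2j)=\chi\,W_{g,n}(b).
\end{equation}
The left side of \eqref{eq:dil} vanishes for $(g,n)=(0,2)$. Finally, $V_{g,n}(0)$ is quasimodular of mixed weight at most $6g-6+2n$.
\end{lemm}

\begin{proof}
Summation against $\tau$ kills constants, and $N_{0,n+p}$ has degree less than $p$ when $n\le2$. This gives the first claim.

Insert $z^j+z^{-j}=2\sum_ke_k(j)y^k/(2k)!$ into \eqref{eq:jacobi} and compare powers of $y$. We find, for $f\in\BQ[j^2]$,
\[
\sum_{j\geq1}\tau_jf(j)=(q)_\infty^3\Lambda(f)+\bigl(1-(q)_\infty^3\bigr)\bigl(f(1)-f(0)\bigr).
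\]
Substitute this in \eqref{eq:W} and fix the number $p$ of variables to which $\Lambda$ is applied. By \eqref{eq:dil0}, the other variables contribute the binomial series of $\bigl(1-(1-(q)_\infty^3)\bigr)^{\chi-p}$. This proves $W=(q)_\infty^{3\chi}V$. The sum stops at $p=3g-3+n$ because $\Lambda$ kills $1$ and $j^2$.

Applying \eqref{eq:dil0} to each term of \eqref{eq:W} gives
\[
W_{g,n+1}(b,2)-W_{g,n+1}(b,0)=-\chi W_{g,n}(b)+\sum_{j\ge1}\tau_jW_{g,n+1}(b,2j),
\]
which is \eqref{eq:dil}. The case $(0,2)$ holds because $W_{0,3}(b,2j)$ does not depend on $j$.

Lastly, $\log\Phi(e^u)=2\sum_{k\ge1}\frac{u^{2k}}{(2k)!}\sum_{m\geq1}\sigma_{2k-1}(m)q^m$. Hence $A_r$ is quasimodular of weight at most $2r$, and the bound on the degree of $N_{g,n+p}$ bounds the weight of $V_{g,n}(0)$.
\end{proof}

\section{Cutting and gluing systems}

In this section we take $0<q<1$. The identities that we obtain also hold as identities of formal power series, since they concern sums of series with nonnegative coefficients. The method is to read a system along longer and longer paths in a tree. It is related to the linking pairs of Cohen--Lustig \cite{CL} and to the bijection of Gessel--Reutenauer \cite{GR}.

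\subsection{Gluing along closed curves}
Let $C=\{c_1,\dots,c_s\}$ be a family of disjoint, pairwise non-isotopic, essential simple closed curves. Some components of $\partial\Sigma$ may be marked. A system $\gamma$ restricts to a system on $\Sigma\setminus C$, in which the new boundary components are unmarked and the components of $\gamma$ equal to some $c_i$ are discarded.

\begin{prop}\label{gluing}
Let $\eta$ be a system on $\Sigma\setminus C$ with $m_i>0$ ends on each side of $c_i$. Consider the systems $\gamma$ which restrict to $\eta$, up to Dehn twists about the $c_i$.
\begin{enumerate}
\item Their total weight is $m_1\cdots m_s\wt(\eta)$.
\item Assume that all arcs of $\gamma$ end at marked points, and choose $\gamma$ with probability proportional to its weight. Let $\alpha\ne\alpha'$ be lifted arcs of $\eta$ ending on the same side of a lift $\tilde c$ of some $c_i$. Count the pairs of strands $(\beta,\beta')$ extending $(\alpha,\alpha')$ such that, beyond $\tilde c$, the end of $\beta$ comes before that of $\beta'$. The expectation of this number depends only on the restriction of $\eta$ to the piece containing $\alpha$.
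\end{enumerate}
\end{prop}

\begin{proof}
Let $\CT$ be the tree with a vertex for each lifted piece and a \emph{cut edge} for each lift of a curve of $C$. At each vertex, add a \emph{terminal edge} for each possible end on $\partial\Sigma$ in that lifted piece. The edges at a vertex are cyclically ordered. Paths in $\CT$ are reduced and unoriented. A finite path with at least two edges has trivial stabilizer, and no element of $\Gamma$ reverses a path.

Let $u_i$ be the multiplicity of $c_i$ in $\gamma$. Apart from the lifts of the $c_i$ and of the closed curves inside the pieces, each strand follows a maximal path of $\CT$. Let $w(p)$ be the number of strands containing a finite path $p$. On paths with two edges, $w$ records the multiplicities of the arcs of $\eta$.

If $p$ consists of cut edges, the numbers $w(epe')$ form a table $x(p)$, with margins $w(ep)$ and $w(pe')$. We order both $e$ and $e'$ from left to right as seen when travelling along $p$. This table is periodic if $p$ is a single edge, and finite otherwise. Two strands with no common cut edge cross exactly when their restrictions to some piece cross. Two strands whose common cut edges form a finite path $p$ cross exactly when they give an inversion of $x(p)$. Therefore
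\begin{equation}\label{eq:cr}
\cro(\gamma)=\cro(\eta)+\sum_iu_im_i+\sum_{p\bmod\Gamma}\inv x(p).
\end{equation}

We now build $\gamma$ at random. Choose the tables $x(p)$ in order of increasing length of $p$, one for each $\Gamma$-orbit, according to the table law. This makes sense, because the margins of $x(p)$ are given by $\eta$ or by earlier tables. The Dehn twists translate the columns of the periodic tables, so we take these tables up to translation.

The resulting numbers $w(p)$ come from a unique $\Gamma$-invariant multiset of maximal paths. Modulo $\Gamma$, there are only finitely many pairs consisting of such a path and a subpath with two edges. So each maximal path is finite or periodic. The outcomes are thus exactly the systems $\gamma$ over $\eta$ with all $u_i=0$, up to twists, and there are countably many of them.

The probability of an outcome is the product of the probabilities of its tables. We compute the exponent of $(q)_{w(p)}$ in this product, for a path $p$ with at least two edges. Let $\iota\in\{0,1,2\}$ be the number of its two extreme edges which are cut edges. Then $w(p)$ occurs:
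\begin{itemize}
\item $\iota$ times as a margin, each time with exponent $+1$;
\item once as the total of a table if $\iota=2$, with exponent $-1$;
\item once as an entry if $p$ has at least three edges, with exponent $-1$.
\end{itemize}
The net exponent is $+1$ for the arcs of $\eta$ which meet $C$, it is $-1$ for the arcs of $\gamma$ which cross $C$, and it is $0$ otherwise.

If the product is stopped at tables of length $R$, there remains a factor $\Pi_{R+1}/\Pi_{R+2}$, where $\Pi_r$ is the product of the $(q)_{w(p)}$ over the orbits of paths with $r$ edges. For large $r$, the paths of positive weight correspond to the positions along the closed components, so this factor equals $1$. By \eqref{eq:cr}, the probability of $\gamma$ is therefore
\[
\frac{\wt(\gamma)}{\wt(\eta)\prod_im_i(1-q^{m_i})}.
\]
These probabilities add up to $1$. Summing over the $u_i$ multiplies the total weight by $\prod_i(1-q^{m_i})^{-1}$, which proves (1).

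For (2), label each strand crossing $\tilde c$ by its arc on the side of $\alpha$. At each stage of the construction these strands fall into ordered blocks, according to the path that they follow beyond $\tilde c$. The first blocks are the columns of $x(\tilde c)$, and the block of a path $p$ is split according to $x(p)$.

At a given stage, order each block as a Mallows word, and consider the expected number of pairs as in (2). Pairs lying in different blocks are already decided, and the others contribute a sum over the blocks. Each block is split with the law obtained by cutting a Mallows word. So this expectation is a bounded martingale.

Strands with different labels have different ends beyond $\tilde c$. Hence the martingale converges to the number that we are counting. Its mean is the corresponding expectation for a periodic Mallows word in the labels, and this depends only on the piece containing $\alpha$.
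\end{proof}

The stabilizer of the curves $c_i$, with their sides, is an extension of $\Mod(\Sigma\setminus C)$ by the group of twists about $C$. So (1) also holds for sums over orbits weighted by $1/|\Stab|$.

The proof of (1) applies as well to a curve parallel to a marked boundary component with $b$ ends. The piece between them is an annulus crossed by $b$ arcs, of weight $(1-q)^{-b}$, and there is no sum over $u_i$. It follows that marking a boundary component multiplies $Z$ by
\begin{equation}\label{eq:rho}
\rho(b)=b\,(1-q^b)(1-q)^{-b}.
\end{equation}
We put $\rho(0)=1$.

\subsection{Pairs of pants}
Choose a partition $\lambda$ with probability $(q)_\infty q^{|\lambda|}$, and for $s\in\BZ$ let $X=\#\{i\ge1:\lambda_i-i+s\ge0\}$. The Durfee rectangle decomposition gives
\begin{equation}\label{eq:durfee}
\mathbb P(X=a)=\frac{(q)_\infty\,q^{a(a-s)}}{(q)_a(q)_{a-s}}.
\end{equation}
Let $h(s)$ be the mean of $X$. Then $h(s)-h(s-1)$ is the probability that $-s$ is one of the $\lambda_i-i$. The one-point formula of Bloch--Okounkov \cite{BO} states that $\mathbb E\sum_iz^{\lambda_i-i}=\Phi(z)/(z-1)$ for $1<|z|<1/q$. Writing $\Phi(z)=\sum_k\varphi_kz^k$, with $\varphi_k=\varphi_{-k}$ and $\sum\varphi_k=1$, we obtain
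\begin{equation}\label{eq:h}
h(s)=\sum_k\varphi_k\max(s+k,0),\qquad h(s)-h(-s)=s.
\end{equation}
A \emph{seam} of a pair of pants is the simple arc joining two distinct boundary components.

\begin{prop}\label{pants}
Let $b_1+b_2+b_3$ be even. The systems on a pair of pants with $b_i$ ends on $\partial_i$, including the empty system if $b=0$, have total weight $(q)_\infty^{-3}$. For the associated probability law, the mean multiplicity of the seam from $\partial_1$ to $\partial_2$ is
\[
h\bigl(\tfrac{b_1+b_2-b_3}2\bigr)-h\bigl(\tfrac{b_2-b_1-b_3}2\bigr)-h\bigl(\tfrac{b_1-b_2-b_3}2\bigr)+h\bigl(\tfrac{-b_1-b_2-b_3}2\bigr).
\]
\end{prop}

\begin{proof}
Choose signs $\varepsilon_1,\varepsilon_2,\varepsilon_3$. For each lift $\tilde c$ of $\partial_i$, take as a vertex the terminal endpoint of $H(\tilde c)$ if $\varepsilon_i=1$, and the initial one if $\varepsilon_i=-1$, in counterclockwise order. Joining these vertices according to the lifted seams gives a spiralling ideal triangulation. Its dual tree is trivalent, with three orbits of edges.

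Call a path or a ray of this tree \emph{peripheral} if it always turns in the same direction. A peripheral ray runs through the fan of edges at a vertex. It is \emph{inward} if it runs towards the corresponding $\tilde c$, and \emph{outward} otherwise. Strands follow lines of the tree, and the arcs are the lines with two inward tails.

Define $w(p)$ as before for non-peripheral paths, and put $w(p)=\infty$ for peripheral ones. Each path $p$ has a $2\times2$ table, whose off-diagonal entries $X(p),Y(p)$ are finite, and $\cro=\sum_{p\bmod\Gamma}X(p)Y(p)$. For an edge $e$, let $X(e)$ count the strands joining the two intervals of the surrounding quadrilateral which terminate at the endpoints of $e$. Put $s(e)=X(e)-Y(e)$.

Consider the fan at a vertex on a lift of $\partial_i$. The sum of $s$ over one period of the fan is the number of strands which enter the fan and run counterclockwise, minus the number which leave it after running counterclockwise, with each strand directed counterclockwise. Strands which both enter and leave cancel. So, writing $s_{ij}$ for the edge between $\partial_i$ and $\partial_j$,
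\begin{equation}\label{eq:flux}
s_{ij}+s_{ik}=\varepsilon_i\bigl(\#\{\text{inward tails at }\partial_i\}-\#\{\text{outward tails at }\partial_i\}\bigr).
\end{equation}
For a system this gives $s_{jk}=\frac12(\varepsilon_jb_j+\varepsilon_kb_k-\varepsilon_ib_i)$.

We again build the system at random. For each of the three edges, choose $X(e)$ with the law \eqref{eq:durfee} for this value of $s$. For longer paths use the table law. If the path is peripheral, one diagonal entry is infinite, and we use the limit of this law, in which the factors $(q)_\infty$ cancel.

The outcome is an invariant multiset of non-peripheral lines, with finitely many changes of turning direction modulo $\Gamma$. Hence each line is periodic or has two peripheral tails, and there are countably many outcomes. Count exponents as in Proposition~\ref{gluing}. The tables of length at most $R$ have probability
\[
(q)_\infty^3\;q^{\sum X(p)Y(p)}\;\Pi_{R+1}/\Pi_{R+2},
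\]
where $\Pi_r$ now involves only the non-peripheral paths.

Lengthening a long peripheral end of a path does not change its weight. So, when a large $r$ increases by one, $\Pi_r$ gains exactly one factor for each orbit of non-periodic lines, namely $(q)_a$ with $a$ its multiplicity. In particular the ratio $\Pi_{R+1}/\Pi_{R+2}$ is eventually constant.

If inward and outward tails occur at the same boundary component, their translates cross infinitely often, and the outcome has probability zero. By \eqref{eq:flux}, the remaining outcomes are exactly the systems with $b_i$ ends on $\partial_i$. Each has probability $(q)_\infty^3\wt$. This proves the first claim, and shows that $X(e)$ has mean $h(s(e))$.

Now fix $\varepsilon_3=-1$. Let $p_1,p_2,p_1',p_3$ be the vertices, in counterclockwise order, of a quadrilateral around an edge $p_2p_3$, and let $H_1,H_2,H_1',H_3$ be the corresponding intervals. The number $X_{\varepsilon_1\varepsilon_2}$ attached to this edge counts the strands from $(p_1,p_2)$ to $(p_1',p_3)$. The first interval contains $H_2$ exactly when $\varepsilon_2=1$, and the second contains $H_1'$ exactly when $\varepsilon_1=-1$. Hence
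\[
X_{-+}-X_{++}-X_{--}+X_{+-}
\]
is the number of strands from $H_2$ to $H_1'$, which is the multiplicity of the seam. Taking means gives the formula.
\end{proof}

\section{Mirzakhani's recursion for systems}

\subsection{Loops and markers}
Let $\beta$ be an oriented strand. A \emph{loop} of $\beta$ is a minimal subsegment whose two endpoints have the same projection to $\Sigma$. The \emph{markers} of $\beta$ are its loops and its endpoints on the boundary. No loop contains another, so the markers are linearly ordered. Only the lifts of simple closed curves have no markers.

The following facts are familiar from \cite{Mir,LT}.

\begin{lemm}\label{span}
Project to $\Sigma$ the smallest segment of $\beta$ containing two consecutive markers, and add the boundary components on which it ends. A regular neighbourhood of the resulting graph is an essential pair of pants or one-holed torus, called the \emph{span}. It is a pair of pants if one of the markers is an endpoint. The graph is contained in the realization of the span with geodesic boundary.
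\end{lemm}

\begin{proof}
The interior of the segment embeds, since otherwise there would be a further loop between the two markers. Each endpoint is attached to this interior or to the boundary. So the graph has Euler characteristic $-1$.

No boundary curve of its neighbourhood bounds a disc. Indeed, such a disc would be a geodesic polygon with at most two corners, or with at most four corners of which two are right angles and, if there are four, all are right angles. The only other possibility is that $\Sigma$ is a torus.

In the cover associated with the span, the distance to the convex core is a convex function along the segment. At each endpoint it either vanishes or equals its value at an interior point. It is therefore constant, and hence zero.
\end{proof}

A loop determines the element of $\Gamma$ which sends its initial point to its final point. We attach to the loop the attracting fixed point $\xi$ of this element. The strand $\beta$ does not cross the axis of this element, because $\beta$ meets its own translate.

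\begin{lemm}\label{invariance}
Let $Y$ be a compact hyperbolic surface with geodesic boundary, and consider a geodesic segment between two given boundary lines of $\tilde Y$. Let $\xi_{\rm first}$ and $\xi_{\rm last}$ be the points attached to its first and last loops. The formal difference $[\xi_{\rm last}]-[\xi_{\rm first}]$, taken to be $0$ if there is no loop, depends neither on the segment nor on the metric. If the two lines cover different boundary components, the same holds for the existence of a loop, and for $\xi_{\rm first}$ and $\xi_{\rm last}$ separately.
\end{lemm}

\begin{proof}
The metrics and segments form a connected space, so we prove local constancy. Having no loop is an open condition. The first loop ends at the first time at which the projected segment returns to an earlier point. This earlier point is unique and the crossing is transverse. So the first loop varies continuously, unless it is the whole segment, and the same is true of the last loop.

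If a loop is the whole segment, then nearby segments have at most one loop, and the difference is $0$ throughout. This cannot happen when the endpoints lie on different boundary components.
\end{proof}

\subsection{The recursion}
For integers $x\equiv m\pmod2$, set
\[
D(x,m)=2h\bigl(\tfrac{x-m}2\bigr)-2h\bigl(\tfrac{-x-m}2\bigr).
\]
This function is odd in $x$. We put $Z_{0,1}=Z_{0,2}=0$.

\begin{prop}\label{recursion}
Suppose that $b_1>0$ and that $\sum b_i$ is even, and let $I=\{2,\dots,n\}$. Then $Z_{0,3}(b)=(q)_\infty^{-3}$ and
\[
(q)_\infty^3\,b_1Z_{1,1}(b_1)=\tfrac12\sum_{m>0}mD(b_1,2m).
\]
In all other cases,
\begin{align*}
(q)_\infty^3\,b_1Z_{g,n}(b)={}&\frac12\sum_{j\in I}\sum_{m>0}m\bigl(D(b_1+b_j,m)+D(b_1-b_j,m)\bigr)Z_{g,n-1}(m,b_{I\setminus j})\\
&+\frac12\sum_{m,m'>0}mm'D(b_1,m+m')\Bigl(Z_{g-1,n+1}(m,m',b_I)\\
&\qquad\qquad+\sum_{\substack{g'+g''=g\\ J\sqcup J'=I}}Z_{g',|J|+1}(m,b_J)\,Z_{g'',|J'|+1}(m',b_{J'})\Bigr).
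\end{align*}
\end{prop}

\begin{proof}
The case $(0,3)$ is Proposition~\ref{pants}. In the other cases, follow each of the $b_1$ ends on $\partial_1$ up to its second marker. The span is a pair of pants containing $\partial_1$. If $G_P$ denotes the number of ends whose span is $P$, we get the McShane identity
\[
b_1=\sum_PG_P.
\]

By Lemma~\ref{span}, an end has span $P$ exactly when it meets a second marker before leaving $P$. Call the boundary curves of $P$ which are not in $\partial\Sigma$ its cut curves. An arc of $P$ from $\partial_1$ to a cut curve is either a seam or non-simple. By Lemma~\ref{invariance}, a segment in its class has a loop only in the second case. So $G_P$ equals $b_1$ minus the multiplicities of the seams from $\partial_1$ to the cut curves. In particular, $G_P$ depends only on the restriction of $\gamma$ to $P$.

By Proposition~\ref{pants} and \eqref{eq:h}, the mean of $G_P$ is $D(b_1,m+m')$ if $P$ has two cut curves, with $m$ and $m'$ ends. It is $\frac12\bigl(D(b_1+b_j,m)+D(b_1-b_j,m)\bigr)$ if $P$ contains $\partial_j$ and has one cut curve, with $m$ ends.

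Suppose that $G_P>0$. Then $\gamma\cup\partial\Sigma$ contains a spine of $P$, so $\gamma$ meets every simple closed geodesic which crosses a cut curve. Hence $\gamma$ fills $\Sigma$ if and only if it crosses every cut curve and its restriction fills $\Sigma\setminus P$.

Now multiply the McShane identity by $\wt(\gamma)/|\Stab\gamma|$ and sum over the orbits of filling systems. This gives a sum over the orbits of pairs $(\gamma,P)$, to which we apply Proposition~\ref{gluing}(1). The factor $\frac12$ in the terms with two cut curves accounts for their ordering. In the case $(1,1)$ the two cut curves are the two sides of a single curve.
\end{proof}

\subsection{Proof of Theorem~\ref{bordered}}
By symmetry in the $b_i$ and induction on $|\chi|$, it suffices to show that $W_{g,n}$ satisfies Proposition~\ref{recursion}. Let $D_0$ be the value of $D$ at $q=0$, and let $T$ be the shift $x\mapsto x+2$. By \eqref{eq:h}, we have $D=\Phi(T)D_0$ in the first variable.

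Let $f$ be an odd function on a parity class of $\BZ$, and put
\[
u_f(x)=\tfrac12\sum_{m>0}f(m)D_0(x,m).
\]
Then $u_f$ is the odd solution of $(T+T^{-1}-2)u_f=f$ which vanishes for $|x|\le2$. It is a polynomial whenever $f$ is.

Setting $q=0$ in Proposition~\ref{recursion} gives a recursion for $N_{g,n}(b)$, with kernel $D_0$, valid for positive $b$. By the last remark, both sides are polynomial on the parity classes of $b_2,\dots,b_n$. So the recursion remains valid when some of these vanish.

Apply this recursion to each term of \eqref{eq:W}. Put $f(x)=xW_{g,n}(x,b_I)$. The terms in which $\partial_1$ is paired with one of the $p$ added boundary components sum to $\sum_{j\ge1}\tau_j(T^j+T^{-j})u_f(b_1)$. Since $W_{0,1}=W_{0,2}=0$, the remaining terms sum to $\mathcal R_0(b_1)$, where $\mathcal R_0$ is the right side in Proposition~\ref{recursion} with $D_0$ in place of $D$ and $W$ in place of $Z$. In the cases $(0,3)$ and $(1,1)$ this right side is supplied by the term $p=0$, and for $(0,3)$ it is $\mathcal R_0(x)=x$.

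All these functions are odd in $b_1$. So, on the whole parity class,
\[
\mathcal R_0=f-\sum_{j\ge1}\tau_j(T^j+T^{-j})u_f=-\sum_{j\ge0}t_j(T^j+T^{-j})u_f=(q)_\infty^3\,\Phi(T)^{-1}f,
\]
where the last equality is \eqref{eq:jacobi}. Applying $\Phi(T)$ turns $D_0$ into $D$ and fixes the function $x$. This is the required recursion. Hence $Z_{g,n}(b)=W_{g,n}(b)$ for $b\neq0$, and Lemma~\ref{W} concludes the proof.\qed

\section{Proof of the exact formula}

\subsection{Localizing the crossings}
Assume from now on that $\chi\le-2$. A \emph{small} subsurface is an essential annulus, a one-holed torus, or a pair of pants with no two boundary curves isotopic. Its boundary curves which are not in $\partial\Sigma$ are its cut curves. For a small subsurface $Y$, write $b_Y$ for the entries of $b$ on $\partial Y\cap\partial\Sigma$, and $b'$ for the other entries.

\begin{prop}\label{local}
There are power series $\psi(b)$, with $\psi(0)=0$, and $\kappa_Y(b_Y,m)$ such that, whenever $\chi\le-2$ and for every $b$,
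\begin{equation}\label{eq:local}
q\frac{d}{dq}Z_{g,n}(b)=\sum_{i=1}^n\psi(b_i)Z_{g,n}(b)+\sum_Y\sum_{m}\kappa_Y(b_Y,m)\,Z_{\Sigma\setminus Y}(m,b').
\end{equation}
Here $Y$ runs over the topological types of small subsurfaces with numbered cut curves, and $m$ runs over the tuples of positive integers indexed by these curves. The series $\kappa_Y(b_Y,m)$ depends only on $b_Y$, $m$ and the homeomorphism type of $Y$, and not on $\Sigma$.
\end{prop}

\begin{proof}
Mark every boundary component with $b_i>0$. By \eqref{eq:rho} this multiplies $Z$ by $\prod\rho(b_i)$. All arcs now have multiplicity one, so $\wt(\gamma)=q^{\cro(\gamma)}(1-q)^{-\sum b_i/2}$. The derivatives of these explicit factors produce the terms $\psi(b_i)$. It remains to show that
\[
\sum_{[\gamma]}\cro(\gamma)\wt(\gamma)/|\Stab\gamma|,
\]
divided by $\prod\rho(b_i)$, has the form of the last sum in \eqref{eq:local}.

\smallskip
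\emph{Step 1: a decomposition of $\cro(\gamma)$.} The number $4\cro(\gamma)$ counts the $\Gamma$-orbits of crossing pairs $(\beta,\beta')$ in which $\beta$ is oriented. The pairs in which $\beta$ covers a simple closed curve contribute $2\sum_cu_c\,i(\gamma,c)$, where $u_c$ is the multiplicity of $c$ in $\gamma$.

Consider any other oriented strand $\beta$, with ends $\beta^\pm$. Each of its markers has a point of the circle attached to it: the point $\xi$ for a loop, and the marked point for an endpoint. If $\beta$ is a finite arc, these points run from $\beta^-$ to $\beta^+$. Otherwise they form a bi-infinite sequence, invariant under the stabilizer of $\beta$, which converges to $\beta^\pm$.

Let $\beta'$ cross $\beta$. Then no marker point of $\beta$ is an end of $\beta'$, since $\beta$ does not cross the axes of its loops. If $\mathbf 1_{\beta'}$ is the indicator function of one side of $\beta'$, we therefore have
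\begin{equation}\label{eq:tele}
1=\bigl(\mathbf 1_{\beta'}(\beta^+)-\mathbf 1_{\beta'}(\beta^-)\bigr)\sum_{\xi,\xi'\text{ consecutive}}\bigl(\mathbf 1_{\beta'}(\xi')-\mathbf 1_{\beta'}(\xi)\bigr),
\end{equation}
with finitely many nonzero terms.

Assign each pair of consecutive markers to its span. If the span is a pair of pants with two isotopic boundary curves, replace it by the one-holed torus that it determines. By Lemma~\ref{span}, two consecutive markers are assigned to a lifted small subsurface $\tilde Y$ exactly when both lie in $\tilde Y$. So the terms of \eqref{eq:tele} assigned to $\tilde Y$ telescope to
\begin{equation}\label{eq:f}
f_Y(\beta,\beta')=\bigl(\mathbf 1_{\beta'}(\beta^+)-\mathbf 1_{\beta'}(\beta^-)\bigr)\bigl(\mathbf 1_{\beta'}(\xi_{\rm last})-\mathbf 1_{\beta'}(\xi_{\rm first})\bigr).
\end{equation}
Here the first and last markers are those of $\beta\cap\tilde Y$. If $\beta$ covers a non-simple closed curve contained in $Y$, we read them as $\beta^-$ and $\beta^+$. We set $f_Y=0$ if there is no marker or if the strands do not cross.

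Let $O_Y(\gamma)$ be the sum of $f_Y$ over the pairs of strands modulo $\pi_1(Y)$. We have shown that
\begin{equation}\label{eq:decomp}
4\cro(\gamma)=2\sum_cu_c\,i(\gamma,c)+\sum_{\chi(Y)=-1}O_Y(\gamma),
\end{equation}
where the last sum is over the isotopy classes of small subsurfaces.

\smallskip
\emph{Step 2: the mean of $O_Y$ is local.} Cut $\Sigma$ along the cut curves of $Y$. Fix the restriction $\eta$ of $\gamma$, and let $\eta_Y$ be its part in $Y$. We claim that the mean of $O_Y$, for the law of Proposition~\ref{gluing}, depends only on $\eta_Y$ and is invariant under homeomorphisms of $Y$.

By Lemma~\ref{invariance}, the difference $[\xi_{\rm last}]-[\xi_{\rm first}]$ is determined topologically by the component of $\eta_Y$ that $\beta$ follows. Only the strands $\beta'$ which pass through the interior of $\tilde Y$ can contribute. For these, the second factor of \eqref{eq:f} is determined by $\eta_Y$.

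The first factor is also determined by $\eta_Y$, unless $\beta$ and $\beta'$ leave $\tilde Y$ through a common lift of a cut curve. Only finitely many orbits of such pairs have a nonzero second factor, because the marker points of $\beta$ are not endpoints of that lift. There are two cases.

If $\beta$ and $\beta'$ follow the same lifted arc of $\eta_Y$, orient them in the same direction. They have the same second factor and opposite first factors, so $f_Y(\beta,\beta')+f_Y(\beta',\beta)=0$.

Otherwise they follow different lifted arcs, which share exactly one lift $\tilde c$ of a cut curve. The first factor is then determined by $\eta_Y$ and by the order of the two ends beyond $\tilde c$. Proposition~\ref{gluing}(2) applies, and the claim follows.

\smallskip
\emph{Step 3: summation.} Call $\eta_Y$ \emph{active} if it contains a non-simple closed curve, or an arc with $[\xi_{\rm last}]\neq[\xi_{\rm first}]$. If $\eta_Y$ is not active, then $O_Y=0$. If it is active, then $\gamma$ contains the graph of Lemma~\ref{span} for two markers in $Y$. So $\gamma$ meets every simple closed geodesic which crosses a cut curve. In that case $\gamma$ fills $\Sigma$ if and only if it crosses every cut curve and $\eta$ fills every piece.

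Multiply \eqref{eq:decomp} by $\wt(\gamma)/|\Stab\gamma|$, sum over the orbits of filling systems, and apply Proposition~\ref{gluing}. By Step 2, a subsurface $Y$ with $\chi(Y)=-1$ contributes the marked count of $\Sigma\setminus Y$, multiplied by a sum over $\eta_Y$ which depends only on $Y$, $b_Y$ and $m$. This sum defines $\kappa_Y$, once it has absorbed the factors $\rho$ for the entries of $b_Y$ and the overcount due to numbering the cut curves.

For the annulus around a curve $c$ with $u_c\geq1$, the system $\gamma$ fills if and only if $m=i(\gamma,c)>0$ and its restriction fills $\Sigma\setminus c$. The proof of Proposition~\ref{gluing} shows that $u_c$ is geometric with ratio $q^m$. So this term has the required form, with $\kappa_Y$ a constant multiple of $m^2q^m/(1-q^m)$, and with the same value $m$ on both sides of the annulus.

The sums over $m$ converge in $\BQ[[q]]$. Indeed, modulo a given power of $q$ only finitely many orbits of systems contribute, and \eqref{eq:decomp} is a finite sum for each of them.
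\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Fix $(g,n)$ with $\chi\le-2$. We add $r$ new boundary components, which we call \emph{holes}. For a family of functions $G_{g,n+r}$, put
\[
\langle G\rangle=\sum_{r\ge0}\frac{x^r}{r!}\sum_{j_1,\dots,j_r\ge0}t_{j_1}\cdots t_{j_r}\,G_{g,n+r}(0,\dots,0,2j_1,\dots,2j_r).
\]
By \eqref{eq:dil}, summing in this way over the holes added to a surface of Euler characteristic $\chi'<0$ multiplies $W$ by $(1+x)^{\chi'}$. By Lemma~\ref{W}, the sum vanishes when the holes are added to a disc or an annulus.

Call a series \emph{proper} if it is a finite sum of terms $a(q)x^e(1+x)^d$ with $e\ge0$ and $e+d<0$. The coefficient of each power of $q$ in a proper series is a rational function of $x$ which vanishes at infinity.

First, $\langle q\,dW/dq\rangle$ is proper. Indeed, differentiating $\langle W\rangle=(1+x)^\chi W_{g,n}(0)$ gives
\[
\Bigl\langle q\frac{dW}{dq}\Bigr\rangle=(1+x)^\chi\,q\frac{d}{dq}W_{g,n}(0)-x(1+x)^{\chi-1}\sum_jq\frac{dt_j}{dq}\,W_{g,n+1}(0,2j).
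\]

Second, $\langle q\,dZ/dq\rangle$ is proper. To see this, apply \eqref{eq:local} to each $\Sigma_{g,n+r}$. Every factor $Z$ which contributes to the right side has a positive argument. By Theorem~\ref{bordered} we may replace it by $W$. The terms involving $\psi$ then sum to a multiple of $x(1+x)^{\chi-1}$.

In the other terms, let $e\le2$ be the number of holes in $\partial Y$, and sum over the remaining holes, which are distributed among the components of the complement of $Y$. Since $\kappa_Y$ does not depend on the ambient surface, it factors out of this sum. The result is zero if some component becomes a disc or an annulus when its holes are filled in. Otherwise it is a multiple of
\[
x^e(1+x)^{\chi-e-\chi(Y)}.
\]
There are finitely many types of such terms. Their degree is $\chi-\chi(Y)\le\chi+1<0$, as required.

Now $Z=W$ unless all arguments vanish, and $t_0=1$. Subtracting, we find that
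\begin{equation}\label{eq:E}
\sum_{r\ge0}\frac{x^r}{r!}\;q\frac d{dq}\bigl(Z_{g,n+r}(0)-W_{g,n+r}(0)\bigr)
\end{equation}
is proper.

We claim that its coefficient of $x^r$ is divisible by $q^{|\chi|+r}$. By Euler's formula, a filling multicurve on $\Sigma_{g,n+r}$ has at least $|\chi|+r$ crossings, which settles the term $Z$. For the term $W$, consider a nonzero summand of \eqref{eq:W} with $p\ge1$. By Theorem~\ref{bordered} at $q=0$, it counts filling systems of $\sum j_i$ disjoint arcs on $\Sigma_{g,n+r+p}$. Euler's formula gives $\sum j_i\ge|\chi|+r+p$. As $q^{j-1}$ divides $\tau_j$, this summand is divisible by $q^{|\chi|+r}$. The summand with $p=0$ is constant, so the claim holds.

The coefficient of each power of $q$ in \eqref{eq:E} is thus a polynomial in $x$ which vanishes at infinity. Hence \eqref{eq:E} is zero. Its term $r=0$ says that $Z_{g,n}(0)-W_{g,n}(0)$ does not depend on $q$. At $q=0$ this difference equals $-\chi(\CM_{g,n})$. Therefore
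\[
\chi(\CM_{g,n})+Z_{g,n}(0)=W_{g,n}(0)=(q)_\infty^{3\chi}\,V_{g,n}(0),
\]
and $V_{g,n}(0)$ is quasimodular of mixed weight at most $6g-6+2n$ by Lemma~\ref{W}.\qed

\begin{thebibliography}{99}

\bibitem{ABC} J.~E. Andersen, G.~Borot, S.~Charbonnier, A.~Giacchetto, D.~Lewa\'nski and C.~Wheeler, \emph{On the Kontsevich geometry of the combinatorial Teichm\"uller space}, preprint (2020).

\bibitem{AS} T.~Aougab and J.~Souto, \emph{Counting curve types}, Amer. J. Math. 140 (2018).

\bibitem{BO} S.~Bloch and A.~Okounkov, \emph{The character of the infinite wedge representation}, Adv. Math. 149 (2000).

\bibitem{Bon} F.~Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem{Bott} R.~Bott, \emph{An application of the Morse theory to the topology of Lie-groups}, Bull. Soc. Math. France 84 (1956).

\bibitem{Budd} T.~Budd, \emph{Double-scaled SYK from boundary metrics of planar maps}, arXiv:2607.01995.

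\bibitem{CFP} P.~Cahn, F.~Fanoni and B.~Petri, \emph{Mapping class group orbits of curves with self-intersections}, Israel J. Math. 223 (2018).

\bibitem{CL} M.~Cohen and M.~Lustig, \emph{Paths of geodesics and geometric intersection numbers I}, Ann. of Math. Stud. 111 (1987).

\bibitem{DN} N.~Do and P.~Norbury, \emph{From double-scaled SYK correlators to Weil--Petersson volumes}, arXiv:2511.21421.

\bibitem{EO} A.~Eskin and A.~Okounkov, \emph{Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials}, Invent. Math. 145 (2001).

\bibitem{GR} I.~Gessel and C.~Reutenauer, \emph{Counting permutations with given cycle structure and descent set}, J. Combin. Theory Ser. A 64 (1993).

\bibitem{GMM} A.~Giacchetto, P.~Maity and E.~Mazenc, \emph{Matrix correlators as discrete volumes of moduli space I}, preprint (2025).

\bibitem{JKMS} D.~Jafferis, D.~Kolchmeyer, B.~Mukhametzhanov and J.~Sonner, \emph{JT gravity with matter, generalized ETH, and random matrices}, arXiv:2209.02131.

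\bibitem{LT} F.~Luo and S.~P. Tan, \emph{A dilogarithm identity on moduli spaces of curves}, J. Differential Geom. 97 (2014).

\bibitem{Mir} M.~Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).

\bibitem{Mon} S.~Mondal, \emph{Asymptotic enumeration of minimally intersecting filling curve systems on closed surfaces}, arXiv:2610.09102.

\bibitem{Nor1} P.~Norbury, \emph{Counting lattice points in the moduli space of curves}, Math. Res. Lett. 17 (2010).

\bibitem{Nor2} P.~Norbury, \emph{String and dilaton equations for counting lattice points in the moduli space of curves}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{Oku} K.~Okuyama, \emph{Discrete analogue of the Weil--Petersson volume in double scaled SYK}, J. High Energy Phys. (2023).

\bibitem{Par} H.~Parlier, \emph{Counting curves with bounded intersection}, arXiv:2610.32723.

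\bibitem{Sap} J.~Sapir, \emph{Orbits of non-simple closed curves on a surface}, preprint (2016).

\bibitem{Trin} M.~Trin, \emph{Thurston's compactification via geodesic currents: the case of non-compact finite area surfaces}, arXiv:2208.10763.

\end{thebibliography}

\end{document}
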